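\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title[Volume growth, ends and splitting]{Volume growth, ends and splitting under nonnegative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
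We show that three classical theorems on nonnegative Ricci curvature hold for complete K\"ahler manifolds with nonnegative holomorphic sectional curvature. If this curvature is nonnegative outside a compact set, then every end has at least linear volume growth and there are finitely many ends. If it is nonnegative everywhere and there is more than one end, then the manifold is the Riemannian product of a line and a closed manifold. The results hold in every dimension and need no other curvature bound. The proofs combine a stability inequality for soap bubbles that involves only the holomorphic sectional curvature, a quasilinear equation with a gradient constraint, and plurisubharmonic envelopes.
\end{abstract}

\maketitle

\section{Introduction}

Nonnegative Ricci curvature restricts a complete non-compact manifold at infinity in three basic ways. The volume grows at least linearly, by a theorem of Calabi and Yau \cite{Yau76}. A manifold with two ends is a product, by the theorem of Cheeger and Gromoll \cite{CG71}. If the curvature condition holds only outside a compact set, the number of ends is still finite, by the work of Cai \cite{Cai91} and Li--Tam \cite{LT92}.

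On a K\"ahler manifold $(M,g,J)$ one also has the holomorphic sectional curvature $H(v)$, the sectional curvature of the plane spanned by $v$ and $Jv$. The condition $H\geq0$ gives no sign for the Ricci curvature. There are even complete manifolds with $H>0$ that carry no complete K\"ahler metric with $\Ric\ge0$ \cite{Liu16}. Much is known about closed manifolds with $H>0$ or $H\ge0$. We mention the diameter bound of Tsukamoto \cite{Tsu57}, the structure theorems of Yang \cite{Yan18}, Matsumura \cite{Mat22} and Zhang--Zhang \cite{ZZ23}, the eigenvalue estimates of Wang--Yang \cite{WY25} and Fan--Wang--Yang \cite{FWY26}, and the volume bound of Datar--Seshadri \cite{DS26}. For open manifolds, Liu's three circle theorem \cite{Liu16} controls holomorphic functions. The geometry at infinity is the subject of the following question, which is the K\"ahler part of a question of Bi and Zhu \cite[Question 1.1]{BZ26}.

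\begin{question}\label{Q}
Does the holomorphic sectional curvature alone govern the volume growth and the number of ends of a complete K\"ahler manifold?
\end{question}

Bi and Zhu proved that there are finitely many ends when $H>0$ outside a compact set. Their proof finds a geodesic line in the region where $H>0$, so it needs strict positivity. Their results on volume growth concern the Ricci and scalar curvatures. We answer Question \ref{Q} by proving the three statements above under the assumption $H\geq0$. Throughout, $M$ is connected, has no boundary and has complex dimension $n$.

\subsection{Minimal volume growth}

Our first theorem is the counterpart of the Calabi--Yau theorem. It applies to each end separately.

\begin{theorem}\label{Thm: volume}
Let $(M,g,J)$ be a complete non-compact K\"ahler manifold with $H\geq0$ outside a compact set. Let $E$ be an unbounded component of the complement of any compact set. Then, for every $o\in M$,
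$$\liminf_{r\to\infty}\frac{\vol(E\cap B_r(o))}{r}>0.$$
\end{theorem}

\subsection{Ends and splitting}

Our second theorem is the counterpart of the theorem of Cai and Li--Tam.

\begin{theorem}\label{Thm: ends}
A complete K\"ahler manifold with $H\geq0$ outside a compact set has finitely many ends.
\end{theorem}

Products of $\mathbb{CP}^{n-1}$ with Riemann surfaces that have cylindrical ends show that linear growth occurs, and so does every finite number of ends. If the curvature condition holds everywhere, there are at most two ends, and the case of two is rigid.

\begin{theorem}\label{Thm: splitting}
Let $(M,g,J)$ be a complete K\"ahler manifold with $H\geq0$ and more than one end. Then $M$ is isometric to $\R\times\Sigma$ for a closed manifold $\Sigma$. The universal cover of $M$ splits off a flat factor $\C$, holomorphically and isometrically.
\end{theorem}

This has the following consequence for homology of codimension one. For the Ricci curvature, see \cite{Yau76,SS01}.

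\begin{corollary}\label{Cor: homology}
A complete non-compact K\"ahler manifold with $H\geq0$ either satisfies $H_{2n-1}(M;\mathbb Z)=0$ or is isometric to $\R\times\Sigma$ with $\Sigma$ closed.
\end{corollary}

\begin{remark}
Theorem \ref{Thm: splitting} corresponds to the two-ended case of the Cheeger--Gromoll theorem. We do not know whether a one-ended manifold with $H\ge0$ that contains a line must split. Our bound for the number of ends in Theorem \ref{Thm: ends} depends on the geometry near the compact set.
\end{remark}

\subsection{The method}

A real hypersurface in a K\"ahler manifold carries the unit vector field $J\nu$. Applying Yano's formula \cite{Yano52} to this field, we find that the potential $\Ric(\nu,\nu)+|A|^2$ in the second variation of area is at least $H(\nu)-h^2/8$, up to a divergence. Here $h$ is the mean curvature. This makes soap bubbles available under a bound on $H$. The use of soap bubbles with an inner obstacle to study volume growth comes from \cite{BZ26}. Because the term $-h^2/8$ has the unfavourable sign, we do not prescribe the mean curvature. We use instead a concavity argument in the spirit of Bavard--Pansu \cite{BP86} and Sternberg--Zumbrun \cite{SZ99}.

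That argument needs the end to have infinite volume, and we prove this by other means. We first show that $M$ has polynomial volume growth, by minimizing an energy that constrains the gradient. Polynomial growth prevents Monge--Amp\`ere mass from being lost at infinity. A plurisubharmonic envelope then gives volume doubling on every ball on which $H\geq0$, including balls that touch the exceptional compact set. This excludes ends of finite volume.

The paper is organized as follows. Section 2 derives the soap bubble inequality and proves Theorem \ref{Thm: volume}, assuming that ends have infinite volume. Section 3 proves that assumption. Section 4 proves Theorem \ref{Thm: ends}, and Section 5 proves Theorem \ref{Thm: splitting} and Corollary \ref{Cor: homology}.

\section{Minimal volume growth}

From now on $M$ is complete and non-compact. We fix a nonempty connected compact smooth domain $K$ such that $H\geq0$ on $M\setminus K$, and write $d_K$ for the distance to $K$.

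\subsection{Hypersurfaces in K\"ahler manifolds}

Let $\Sigma$ be a smooth hypersurface with unit normal $\nu$, shape operator $A=\nabla\nu$ and mean curvature $h=\tr A$. Let $\xi=J\nu$, and let $\cH$ be the orthogonal complement of $\nu$ and $\xi$. Write
$$A\xi=\beta\xi+b,\qquad b\in\cH.$$
The compression of $A$ to $\cH$ has the form $A_++A_-$, where $A_+$ commutes with $J$ and $A_-$ anticommutes with $J$.

\begin{lemma}\label{Lem: Yano}
We have
\begin{equation}\label{Eq: Yano}
\Ric(\nu,\nu)+|A|^2=\ddiv_\Sigma(Jb)+H(\nu)-\frac{h^2}8+2\Big(\beta-\frac h4\Big)^2+3|b|^2+2|A_+|^2.
\end{equation}
Consequently, for every compactly supported $\phi$, the quadratic form
$$Q(\phi)=\int_\Sigma|\nabla\phi|^2-(\Ric(\nu,\nu)+|A|^2)\phi^2$$
satisfies
\begin{equation}\label{Eq: Q}
Q(\phi)\leq\int_\Sigma2|\nabla\phi|^2+\Big(\frac{h^2}8-H(\nu)-2\Big(\beta-\frac h4\Big)^2-2|b|^2-2|A_+|^2\Big)\phi^2.
\end{equation}
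\end{lemma}

\begin{proof}
Since $J$ is parallel, $\nabla^\Sigma_Z\xi$ is the tangential part of $JAZ$. Therefore
$$\ddiv_\Sigma\xi=0,\qquad\nabla^\Sigma_\xi\xi=Jb,\qquad\tr(\nabla^\Sigma\xi\circ\nabla^\Sigma\xi)=|A_-|^2-|A_+|^2.$$
Yano's formula, which follows by commuting derivatives, reads
$$\ddiv_\Sigma(\nabla^\Sigma_\xi\xi)=\Ric_\Sigma(\xi,\xi)+\tr(\nabla^\Sigma\xi\circ\nabla^\Sigma\xi)+\xi(\ddiv_\Sigma\xi).$$
The Gauss equation and the identity $\Ric(\xi,\xi)=\Ric(\nu,\nu)$ give
$$\Ric_\Sigma(\xi,\xi)=\Ric(\nu,\nu)-H(\nu)+h\beta-\beta^2-|b|^2.$$
Combining these with $|A|^2=\beta^2+2|b|^2+|A_+|^2+|A_-|^2$ proves \eqref{Eq: Yano}. For \eqref{Eq: Q}, integrate by parts and use $2|\phi||\nabla\phi||b|\le|\nabla\phi|^2+\phi^2|b|^2$.
\end{proof}

\subsection{The soap bubble inequality}

We identify sets that differ by a null set. We write $P(\Omega)$ for the perimeter of $\Omega$ in $M$, and $\partial\Omega$ for the support of its perimeter measure. Convergence of sets means convergence in $L^1_{loc}$. The only sets with zero perimeter are $\emptyset$ and $M$, which we call {\it trivial}.

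We use the following standard facts about sets that locally minimize perimeter up to an error bounded by a multiple of the volume changed; see \cite{Mag12}.
\begin{itemize}
\item Such a set and its complement both have definite volume density in small balls centered on the boundary. Hence, when the constants are uniform, a limit of boundary points lies on the boundary of the limit set.
\item If the mean curvature is prescribed by a smooth function, the boundary is smooth off a closed set of Hausdorff dimension at most $2n-8$.
\item If, moreover, the perimeter is finite, there are smooth functions $0\le\phi_j\le1$ with compact support in the regular part such that
\begin{equation}\label{Eq: cutoffs}
\phi_j\to1\ \text{ almost everywhere},\qquad\int_{\partial\Omega}|\nabla\phi_j|^2\to0.
\end{equation}
Indeed, the singular set has zero capacity (see \cite{SZ99}), and a cutoff at distance $r$ has energy $O(r^{-2}P(\Omega))$.
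\end{itemize}

\begin{lemma}\label{Lem: bubble}
Let $\Omega$ be a nontrivial set of finite perimeter with $\Sigma=\partial\Omega$ disjoint from $K$. Let $f$ be smooth, with $f$ and $|\nabla f|$ bounded. Suppose that $\Omega$ minimizes
$$\Omega'\longmapsto G(P(\Omega'))+\Gamma\Big(\int_M(1_{\Omega'}-1_\Omega)f\Big)$$
among modifications of small volume with compact support in a neighborhood of $\Sigma$. Here $G$ and $\Gamma$ are smooth near $P(\Omega)$ and $0$ respectively, and $G'>0$. Evaluate their derivatives at these points and put $\mu=-\Gamma'/G'$. Then
\begin{equation}\label{Eq: bubble}
-\big(\Gamma''+\mu^2G''\big)\Big(\int_\Sigma f\Big)^2\leq G'\int_\Sigma\Big(\frac{\mu^2f^2}8+|\mu||\nabla f|\Big).
\end{equation}
\end{lemma}

\begin{proof}
The first variation gives $h=\mu f$ for the outward normal, so the facts above apply. Move $\Sigma$ along normal geodesics with speed $\phi=\phi_j$. The perimeter $P$ and the weighted volume $V$ satisfy
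$$V'=\int_\Sigma f\phi,\qquad V''=\int_\Sigma(fh+\partial_\nu f)\phi^2,\qquad P'=\mu V',\qquad P''=Q(\phi)+\int_\Sigma h^2\phi^2.$$
Minimality therefore gives
$$0\leq G'\Big(Q(\phi)-\mu\int_\Sigma\phi^2\,\partial_\nu f\Big)+(\Gamma''+\mu^2G'')\Big(\int_\Sigma f\phi\Big)^2.$$
Apply \eqref{Eq: Q} with $H(\nu)\geq0$ and let $j\to\infty$.
\end{proof}

\subsection{Soap bubbles with an inner obstacle}

The next proposition is proved in Section 3, independently of this section.

\begin{proposition}\label{Prop: infinite volume}
Every unbounded open subset of $M$ with compact boundary has infinite volume.
\end{proposition}

Let $W$ be an unbounded open set with compact smooth boundary and $\overline W\cap K=\emptyset$. Define
$$a^*(W)=\inf\{P(\Omega):\Omega\subset W,\ W\setminus\Omega\text{ is bounded}\}.$$
The infimum is unchanged if we only require $\vol(W\setminus\Omega)<\infty$. Indeed, for such an $\Omega$ the coarea formula gives radii $r_j\to\infty$ with
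\begin{equation}\label{Eq: truncate}
P\big(\Omega\cup(W\setminus B_{r_j}(o))\big)\le P(\Omega)+o(1).
\end{equation}

\begin{lemma}\label{Lem: no escape}
There are sets $\Omega_j\subset W$ with $\vol(W\setminus\Omega_j)<\infty$ and $P(\Omega_j)\to a^*(W)$ that converge to a nontrivial set. In particular $a^*(W)>0$.
\end{lemma}

\begin{proof}
For $\delta>0$, let $\Omega_\delta$ minimize
$$P(\Omega)^{7/8}+\delta\log\big(1+\vol(W\setminus\Omega)\big)$$
among subsets of $W$. It exists by compactness and lower semicontinuity. Comparison with fixed competitors shows that $P(\Omega_\delta)\to a^*(W)$ as $\delta\to0$. By Proposition \ref{Prop: infinite volume}, $\Omega_\delta$ has infinite volume. It also misses $K$, so it is nontrivial.

We claim that $\partial\Omega_\delta$ meets $\partial W$. Otherwise Lemma \ref{Lem: bubble} applies with $f=1$, $G(P)=P^{7/8}$ and a function $\Gamma$ with $\Gamma''<0$. Since $G''=-G'/(8P)$, the terms containing $\mu^2$ in \eqref{Eq: bubble} cancel. What remains is $-\Gamma''P^2\leq0$, which is false.

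Choose $x\in\partial\Omega_\delta\cap\partial W$ and put $m(s)=\vol(\Omega_\delta\cap B_s(x))>0$. Compare $\Omega_\delta$ with $\Omega_\delta\setminus B_s(x)$. By the concavity of $G$, for small $\delta$ we get
$$P(\Omega_\delta)-P(\Omega_\delta\setminus B_s(x))\leq\tfrac87P(\Omega_\delta)^{1/8}\delta\, m(s)\leq m(s).$$
Hence $P(\Omega_\delta\cap B_s(x))\leq2m'(s)+m(s)$ for almost every $s$. The local isoperimetric inequality near the compact set $\partial W$ now gives $m(s)\geq cs^{2n}$ for $s\le s_0$, with $c,s_0>0$ independent of $\delta$. A subsequential limit of the $\Omega_\delta$ thus has positive volume and misses $K$. Its perimeter is positive and at most $a^*(W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: volume}]
Choose $W\subset E$ as above. For almost every large $r$, the competitor $W\setminus B_r(o)$ shows that $W\cap\partial B_r(o)$ has area at least $a^*(W)>0$. The coarea formula completes the proof.
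\end{proof}

\section{Ends have infinite volume}

We prove Proposition \ref{Prop: infinite volume} by means of two upper bounds for the volume. We make no attempt to optimize their constants.

\subsection{A divergence identity}

Let $u$ be a smooth function. On the set where $v=|\nabla u|>0$, put $\nu=\nabla u/v$ and $S=\nabla^2u$. As before, $\cH$ is the orthogonal complement of $\nu$ and $J\nu$. In this section we write
$$\alpha=S(\nu,\nu),\qquad\tau=S(\nu,J\nu),\qquad\beta=S(J\nu,J\nu),\qquad t=\Delta u-\alpha-\beta.$$
Let $p$ and $w$ be the $\cH$-components of $S\nu$ and $-JSJ\nu$, and put $b=p+w$. Note that $\nabla v=\alpha\nu+\tau J\nu+p$. Let $L=S-JSJ$, and let $L_\cH$ be its compression to $\cH$. Since $\tr L_\cH=2t$, we have
\begin{equation}\label{Eq: trace}
\tfrac12|L_\cH|^2\geq\frac{t^2}n,\qquad\beta^2+\tfrac12|L_\cH|^2\geq\frac{(\beta+t)^2}n.
\end{equation}
Define
$$X_1=v(\tau J\nu-\beta\nu),\qquad X_2=L\nabla u-(\Delta u)\nabla u=v(b-t\nu).$$
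The next lemma is a pointwise real form of Bochner--Kodaira identities of the kind used on closed manifolds in \cite{ZZ23,WY25}.

\begin{lemma}\label{Lem: div}
On $\{v>0\}$ we have
\begin{align*}
\ddiv X_1&=v^2H(\nu)+\beta^2-\alpha\beta+2\tau^2-\beta\Delta u+|w|^2-3\langle p,w\rangle,\\
\ddiv X_2&=(\alpha+\beta)^2+2|b|^2+\tfrac12|L_\cH|^2-(\Delta u)^2.
\end{align*}
\end{lemma}

\begin{proof}
With $Z=\nabla u$ we have $v^2X_1=S(Z,JZ)JZ-S(JZ,JZ)Z$ and $\ddiv JZ=0$. The third derivatives in the divergence combine to
$$(\nabla_{JZ}S)(Z,JZ)-(\nabla_ZS)(JZ,JZ)=v^4H(\nu).$$
Using $\nabla Z=S$ and $\nabla(JZ)=JS$ for the other terms, we obtain
$$\ddiv(v^2X_1)=v^4H(\nu)+v^2\big(|SJ\nu|^2-3\langle JS\nu,SJ\nu\rangle-\beta\Delta u\big).$$
The first formula follows, because
$$|SJ\nu|^2=\beta^2+\tau^2+|w|^2,\qquad\langle JS\nu,SJ\nu\rangle=\alpha\beta-\tau^2+\langle p,w\rangle$$
and $\langle\nabla v,X_1\rangle=v(\tau^2-\alpha\beta)$.

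The two-form $L(J\cdot,\cdot)=dd^cu$ is closed. Tracing this equation gives $\ddiv L=d\Delta u$. Also $\langle L,S\rangle=\frac12|L|^2$, so $\ddiv X_2=\frac12|L|^2-(\Delta u)^2$. Finally, $L$ commutes with $J$ and $L\nu=(\alpha+\beta)\nu+b$. This gives the second formula.
\end{proof}

We combine the two fields with weights that come from a Lagrangian. Let $N\geq2n$ be an integer, to be fixed below in terms of $n$. For $\ve\in(0,1]$ put
$$\varrho(v)=\sqrt{(1-v)^2+\ve^2},\qquad F(v)=F_\ve(v)=v^2\exp\Big(N\int_0^v\frac{ds}{\varrho(s)}\Big).$$
As $\ve\downarrow0$, the function $F_\ve$ increases. It stays bounded on $[0,1/2]$ and tends to infinity on $[1,\infty)$. Define
$$a=\frac{F'}v,\qquad\Phi=vF',\qquad\lambda=\frac F{vF'},\qquad q=\frac{vF''}{F'}.$$
The function $y=F'/F=2/v+N/\varrho$ satisfies $-y^2/2\leq y'\leq y^2/N$, since $|\varrho'|\le1$. Thus $\frac12F'^2\leq FF''\leq(1+\frac1N)F'^2$, and
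\begin{equation}\label{Eq: F1}
a\geq2,\qquad\lambda\leq\frac12,\qquad q\geq1,\qquad\lambda q\leq1+\frac1{2n}.
\end{equation}
Next, $\Phi=(2+Nv/\varrho)F$. We have $\varrho\ge1/2$ for $v\le1/2$, and $\varrho\leq v$ for $v\geq1$. Therefore
\begin{equation}\label{Eq: F2}
\Phi\leq(2+N)F+4\Phi v^2,\qquad\frac{\Phi^2}{F''}\leq2v^2F\leq2F+\frac2N\Phi v^2.
\end{equation}
We also have $\Phi\leq C_\ve F$, with a constant that depends on $\ve$.

\begin{lemma}\label{Lem: Bochner}
Let $U\subset M\setminus K$ be open. Let $u\in C^2(U)$ be smooth on $\{v>0\}$, and put $D=a^{-1}\ddiv(a\nabla u)$, where $a=a(v)$. For every Lipschitz function $\chi$ with compact support in $U$,
$$\int_{\{v>0\}}\chi^2F''\alpha^2\leq C_0\int_U\big(\chi^2aD^2+|\nabla\chi|^2\Phi\big).$$
The constant $C_0$ depends only on $n$, and not on $N$ or $\ve$.
\end{lemma}

\begin{proof}
Let $X=aX_1+\lambda aX_2$ and $m=\beta+t$. We have $va'=(q-1)a$ and $v(\lambda a)'=(1-2\lambda)a$. In particular $D=m+q\alpha$. Lemma \ref{Lem: div} gives
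\begin{align*}
a^{-1}\ddiv(aX_1)&=v^2H(\nu)+(1+q)\tau^2+\beta^2-\alpha\beta-\beta D+|w|^2-3\langle p,w\rangle,\\
a^{-1}\ddiv(\lambda aX_2)&=\lambda\big(\beta^2-m^2+\tfrac12|L_\cH|^2+2|b|^2\big)-\alpha t+(1-2\lambda)\langle p,b\rangle.
\end{align*}
Add these and substitute $w=b-p$:
\begin{align*}
a^{-1}\ddiv X={}&v^2H(\nu)+(1+q)\tau^2+\big|2p-(1+\tfrac\lambda2)b\big|^2+\big(\lambda-\tfrac{\lambda^2}4\big)|b|^2\\
&+\beta^2-\beta D+\lambda\big(\beta^2+\tfrac12|L_\cH|^2\big)-\alpha m-\lambda m^2.
\end{align*}
By \eqref{Eq: trace}, $\beta^2+\frac12|L_\cH|^2\geq(m^2+t^2)/(2n)$. By \eqref{Eq: F1} and $\alpha=(D-m)/q$,
$$-\alpha m-\Big(1-\frac1{2n}\Big)\lambda m^2\geq\frac1q\Big(\frac{m^2}{4n^2}-mD\Big).$$
Since $q\alpha^2\leq2(m^2+D^2)/q$ and $q\geq1$, there are $c,C>0$ depending only on $n$ with
$$\ddiv X\geq ca\big(q\alpha^2+\beta^2+\tau^2+\lambda|b|^2+\lambda t^2\big)-CaD^2.$$
On the other hand,
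$$|X|^2=a\Phi\big((\beta+\lambda t)^2+\tau^2+\lambda^2|b|^2\big).$$
Multiply the inequality by $\chi^2$, integrate by parts, and absorb $2|\chi||\nabla\chi||X|$ by Young's inequality. As $aq=F''$, this gives the assertion.

To justify the integration by parts, insert a cutoff in $v$ that vanishes for $v\leq\delta$ and equals $1$ for $v\geq2\delta$. Since $|X|=O(v)$ on the support of $\chi$, the error is bounded by a multiple of the volume of $\{\delta<v<2\delta\}$ in that support. This tends to zero with $\delta$.
\end{proof}

\subsection{Polynomial volume growth}

We now fix $N\geq\max\{2n,256\,C_0\}$.

\begin{proposition}\label{Prop: polynomial}
There is a constant $C$ such that $\vol\{d_K\leq r\}\leq Cr^C$ for all $r\geq1$.
\end{proposition}

\begin{proof}
For $\sigma\geq1$ define
$$\cE_\ve(\sigma)=\min\Big\{\int_MF_\ve(\sigma|\nabla u|)+\frac{u^2}2\ :\ u\in W^{1,N+2}_{loc}(M),\ u=1\text{ on }K\Big\}.$$
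A minimizer $u$ exists by the direct method, and $0\leq u\leq1$ by truncation. It is continuous because $N+2>2n$. The integrand $Z\mapsto F(|Z|)$ is of class $C^{2,1}_{loc}$ and is smooth for $Z\neq0$. For fixed $\ve$, its Hessian is comparable to $(1+|Z|)^N$ times the identity. By elliptic regularity \cite[Chapter 4]{LU68}, $u$ is $C^2$ on $M\setminus K$ and is smooth there wherever $\nabla u\neq0$.

\medskip
{\bf Claim.} We have $\int_M\Phi(\sigma|\nabla u|)\leq C_1\cE_\ve(\sigma)$, where $C_1$ depends only on $n$.
\medskip

Rescaling the metric preserves the curvature assumption, so we may take $\sigma=1$. Then $\ddiv(a\nabla u)=u$ on $M\setminus K$. For $\delta>0$ let $\psi=(1-\delta-u)_+$, which vanishes near $K$. Let $0\le\zeta\le1$ be a Lipschitz function with compact support, and put
$$I=\int_{\{\psi>0\}}\zeta^2\Phi v^2,\qquad\cE=\cE_\ve(1)+2\int_M|\nabla\zeta|^2\Phi.$$
Since $aD^2=u^2/a\le u^2/2$, Lemma \ref{Lem: Bochner} with $\chi=\zeta\psi$ gives
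\begin{equation}\label{Eq: alpha}
\int\zeta^2\psi^2F''\alpha^2\leq2C_0(\cE+I).
\end{equation}
Testing the equation with $\zeta^2\psi v^2$ gives
$$I=\int\zeta^2\psi\,(uv^2+2\Phi\alpha)+2\int\zeta\psi v^2a\langle\nabla u,\nabla\zeta\rangle.$$
The last term is at most $I/2+2\int|\nabla\zeta|^2\Phi$, and $v^2\leq F$. For the term containing $\alpha$ we use the Cauchy--Schwarz inequality with \eqref{Eq: alpha} and \eqref{Eq: F2}. The result is
$$\frac I2\leq\cE+4\sqrt{C_0}\,(\cE+I)^{1/2}\Big(\cE+\frac IN\Big)^{1/2}\leq\cE+\frac14(I+N\cE).$$
Hence $I\leq(N+4)\cE$.

Since $\Phi\leq C_\ve F$ is integrable, we can let $\zeta\uparrow1$ with $\int|\nabla\zeta|^2\Phi\to0$. Then let $\delta\to0$, and recall that $v=0$ almost everywhere on $\{u=1\}$. We obtain $\int\Phi v^2\leq(N+4)\cE_\ve(1)$. The first inequality in \eqref{Eq: F2} now proves the Claim.

\medskip
The bound $\Phi\leq C_\ve F$ also shows that $\cE_\ve$ is locally Lipschitz in $\sigma$, and it allows differentiation of the energy of a fixed function under the integral sign. At a point of differentiability, use the minimizer $u$ as a competitor for nearby parameters. This gives
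$$\sigma\cE_\ve'(\sigma)=\int_M\Phi(\sigma|\nabla u|)\leq C_1\cE_\ve(\sigma).$$
The competitor $(1-d_K/2)_+$ bounds $\cE_\ve(1)$ independently of $\ve$. Hence $\cE_\ve(\sigma)\leq C\sigma^{C_1}$ for all $\ve$.

Fix $\sigma$ and let $\ve\to0$. A subsequence of the minimizers converges weakly in $W^{1,2}$ to a function $u$ with $u=1$ on $K$. By monotonicity in $\ve$ and lower semicontinuity,
$$\int_MF_\ve(\sigma|\nabla u|)+\frac{u^2}2\leq C\sigma^{C_1}\qquad\text{for every }\ve.$$
This forces $|\nabla u|\leq1/\sigma$ almost everywhere. So $u\geq1/2$ on $\{d_K\leq\sigma/2\}$, and the volume of this set is at most $8C\sigma^{C_1}$.
\end{proof}

\subsection{Plurisubharmonic envelopes}

Let $\omega$ be the K\"ahler form. Our normalization is
$$\omega(Z,JZ)=|Z|^2,\qquad dd^cu(Z,JZ)=\nabla^2u(Z,Z)+\nabla^2u(JZ,JZ).$$
In particular $d\chi\wedge d^c\chi\leq|\nabla\chi|^2\omega$. We use the calculus of Bedford and Taylor \cite{BT82,GZ17} for bounded $\omega$-plurisubharmonic functions $\varphi$, including integration by parts and the Cauchy--Schwarz inequality. We write $\omega_\varphi=\omega+dd^c\varphi$. We also use the following consequence of the local solvability of the Dirichlet problem: if $\varphi$ is the largest $\omega$-plurisubharmonic function below a bounded continuous function $\psi$, then $\omega_\varphi^n=0$ on $\{\varphi<\psi\}$.

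For our application it is essential that the next statement assumes nothing about the curvature on any larger ball.

\begin{proposition}\label{Prop: doubling}
If $B_R(x)\cap K=\emptyset$, then $\vol B_R(x)\leq C(n)\vol B_{R/2}(x)$.
\end{proposition}

\begin{proof}
Rescale so that $R=1$, and let $r=d(x,\cdot)$. Define $\psi=-3$ for $r\leq1/4$, $\psi=1-1/r$ for $1/4\leq r\leq1$, and $\psi=0$ for $r\geq1$. Let $\varphi$ be the largest $\omega$-plurisubharmonic function on $M$ below $\psi$. Then $-3\leq\varphi\leq0$, and $\varphi<0$ on $B_1(x)$.

\medskip
{\bf Step 1.} {\it On $\{\varphi<0\}$, the measure $\omega_\varphi^n$ is carried by $\{r\leq1/4\}$.}

It suffices to show that $\varphi(z)<\psi(z)$ whenever $1/4<r(z)<1$. We use the comparison that underlies the three circle theorem of \cite{Liu16}. Let $\gamma$ be a unit-speed minimizing geodesic from $x$ to $z$, with final velocity $\nu$. For small $\delta>0$, the function $\tilde r=\delta+d(\gamma(\delta),\cdot)$ is smooth near $z$ and touches $r$ from above at $z$. The index form of the field $(s-\delta)J\gamma'(s)$ and the assumption $H\geq0$ give $\nabla^2\tilde r(J\nu,J\nu)\leq1/(r-\delta)$ at $z$. So $\tilde\psi=1-1/\tilde r$ satisfies, at $z$,
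$$(\omega+dd^c\tilde\psi)(\nu,J\nu)\leq1-\frac2{r^3}+\frac1{r^2(r-\delta)}.$$
This is negative for small $\delta$. If $\varphi(z)=\psi(z)$, then $\tilde\psi$ touches $\varphi$ from above at $z$, which forces $\omega+dd^c\tilde\psi\geq0$ there. This is a contradiction.

\medskip
{\bf Step 2.} {\it Upper bounds for the measures $T_j=\omega_\varphi^j\wedge\omega^{n-j}$.}

For $j<n$ put $T=\omega_\varphi^j\wedge\omega^{n-1-j}$, so that $T_{j+1}-T_j=dd^c\varphi\wedge T$. Let $\chi$ be smooth with compact support. Integration by parts and the Cauchy--Schwarz inequality give
$$\int\chi^2(4+\varphi)\,dd^c\varphi\wedge T\leq\int(4+\varphi)^2\,d\chi\wedge d^c\chi\wedge T.$$
Since $1\leq4+\varphi\leq4$, it follows that
\begin{equation}\label{Eq: CLN}
\int\chi^2\,T_{j+1}\leq\int\big(4\chi^2+16|\nabla\chi|^2\big)T_j.
\end{equation}
Applying this with $n$ nested cutoffs yields
\begin{equation}\label{Eq: inner mass}
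\int_{\{r\leq1/4\}}\omega_\varphi^n\leq C(n)\vol B_{1/2}(x).
\end{equation}
Fix a smooth function $\rho\geq0$ with $|\nabla\rho|\leq2$ and $|\rho-r|\leq1$. By Proposition \ref{Prop: polynomial}, $\int e^{-\eta\rho}\,T_0<\infty$ for every $\eta>0$. By \eqref{Eq: CLN} and induction, the same holds for each $T_j$. We may therefore integrate by parts with the weight $\chi=e^{-\eta\rho}$.

\medskip
{\bf Step 3.} {\it No mass is lost at infinity.}

For $\delta\in(0,1)$ let $G(s)=-s/(\delta-s)$ on $[-3,0]$. Then $0\le G\le1$, $G'<0$ and $G^2/|G'|\leq12G/\delta$. With $\chi=e^{-\eta\rho}$ and $G=G(\varphi)$,
\begin{align*}
\int\chi^2G\,(T_{j+1}-T_j)&=\int\chi^2|G'|\,d\varphi\wedge d^c\varphi\wedge T-2\int\chi G\,d\chi\wedge d^c\varphi\wedge T\\
&\geq-\int\frac{G^2}{|G'|}\,d\chi\wedge d^c\chi\wedge T\ \geq\ -\frac{48\eta^2}\delta\int\chi^2G\,T_j.
\end{align*}
Iterate over $j$, and use Step 1 together with $G(0)=0$. For $48\eta^2<\delta$ we find
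$$\Big(1-\frac{48\eta^2}\delta\Big)^n\int\chi^2G(\varphi)\,\omega^n\leq\int_{\{r\leq1/4\}}\omega_\varphi^n.$$
Let $\eta\to0$ and then $\delta\to0$. The left side tends to $n!\vol\{\varphi<0\}$, which is at least $n!\vol B_1(x)$. Now \eqref{Eq: inner mass} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: infinite volume}]
Let $W$ be unbounded and open with compact boundary. Choose $x_j\in W$ with $R_j=d_K(x_j)\to\infty$. The ball $B_{R_j}(x_j)$ misses $K$. It contains a unit ball centered at a point of the compact set $\{d_K=1\}$, so its volume has a positive lower bound independent of $j$. By Proposition \ref{Prop: doubling}, the same is true of $B_{R_j/2}(x_j)$. These smaller balls leave every compact set. For large $j$ they miss $\partial W$ and hence lie in $W$. Thus $\vol W=\infty$.
\end{proof}

\section{Counting ends}

The idea is to separate each end from the others by an area-minimizing boundary that passes through $K$. We then show that the regions so obtained overlap at most twice. Minimizing sequences may lose area at infinity, so we work with a relaxed functional.

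Let $W$ be an open set with compact smooth boundary such that $W$ and $M\setminus W$ are both unbounded. Let $\cC(W)$ be the class of sets of finite perimeter that differ from $W$ by a bounded set. Define
$$a(W)=\inf_{\cC(W)}P,\qquad P_W(\Omega)=\inf\Big\{\liminf_{j\to\infty}P(\Omega_j):\Omega_j\in\cC(W),\ \Omega_j\to\Omega\Big\}.$$
The functional $P_W$ is lower semicontinuous and satisfies $P_W\geq P$. Its minimum is $a(W)$. We call the sets that attain it {\it $W$-minimizers}. They form a nonempty compact family, and their complements are the $(M\setminus\overline W)$-minimizers.

If $\Omega$ and $\Omega'$ have finite perimeter and differ by a bounded set, then
\begin{equation}\label{Eq: local}
P_W(\Omega')-P(\Omega')=P_W(\Omega)-P(\Omega).
\end{equation}
To see this, let $\Omega_j\to\Omega$ with $\Omega_j\in\cC(W)$. After passing to a subsequence, the coarea formula gives a large ball $B$ on whose boundary the traces of $\Omega_j$ converge to the trace of $\Omega$. Replace $\Omega_j$ by $\Omega'$ inside $B$. Lower semicontinuity of the perimeter in $B$ gives one inequality in \eqref{Eq: local}, and symmetry gives the other. In particular, $W$-minimizers minimize perimeter under compactly supported modifications.

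\begin{lemma}\label{Lem: nontrivial}
There is a nontrivial $W$-minimizer.
\end{lemma}

\begin{proof}
We may assume that some $W$-minimizer is trivial. Passing to complements if necessary, we may assume that it is $\emptyset$. Changing $W$ by a bounded set, we may also assume that $\overline W\cap K=\emptyset$.

Take $\Omega_j\in\cC(W)$ with $\Omega_j\to\emptyset$ and $P(\Omega_j)\to a(W)$. For a suitable large ball $B\supset\partial W$ and along a subsequence, the sets $(\Omega_j\cap W)\setminus B$ have perimeter at most $P(\Omega_j)+o(1)$. Hence $a^*(W)=a(W)$. By \eqref{Eq: truncate}, the sets in Lemma \ref{Lem: no escape} satisfy $P_W=P$. Their nontrivial limit is therefore a $W$-minimizer.
\end{proof}

\begin{proposition}\label{Prop: touch}
There is a $W$-minimizer whose boundary meets $K$.
\end{proposition}

\begin{proof}
Choose a smooth bounded function $f>0$ with
$$\int_Mf=1,\qquad\int_Kf>\frac12,\qquad|\nabla f|\leq C_2f$$
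for some constant $C_2$. By Proposition \ref{Prop: polynomial}, a smoothing of a multiple of $e^{-\Lambda d_K}$ will do for large $\Lambda$. The function $s(\Omega)=\int_\Omega f$ is continuous under convergence of sets. If $s(\Omega)=1/2$, then $\Omega$ and its complement both meet $K$ in positive volume. Since $K$ is connected, $\partial\Omega$ then meets $K$.

Suppose that the proposition fails. Then no $W$-minimizer has $s=1/2$. By Lemma \ref{Lem: nontrivial}, and after passing to complements if necessary, some $W$-minimizer has $0<s<1/2$. By compactness there is a largest such value $s_0$. Also by compactness and lower semicontinuity, there is $c>0$ such that
\begin{equation}\label{Eq: weighted area}
\int_{\partial^*\Omega}f\geq c\qquad\text{whenever }s_0\leq s(\Omega)\leq\frac12,
\end{equation}
where $\partial^*\Omega$ is the reduced boundary.

Fix $\kappa>2C_2/c$. For $\delta>0$, let $\Omega_\delta$ minimize
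$$P_W(\Omega)-\delta e^{\kappa s(\Omega)}\qquad\text{subject to}\quad s(\Omega)\leq\frac12.$$
Comparison with a $W$-minimizer at level $s_0$ shows that $s(\Omega_\delta)\geq s_0$ and that $P_W(\Omega_\delta)\to a(W)$ as $\delta\to0$. Every subsequential limit is thus a $W$-minimizer, and so $s(\Omega_\delta)\to s_0$. For small $\delta$ the constraint is therefore inactive. By \eqref{Eq: local}, the sets $\Omega_\delta$ then satisfy uniform density estimates near $K$. It follows that $\partial\Omega_\delta\cap K=\emptyset$ for small $\delta$, since otherwise the boundary of a limit would meet $K$.

By \eqref{Eq: local} again, Lemma \ref{Lem: bubble} applies to $\Omega_\delta$ with $G(P)=P$, $\mu=\delta\kappa e^{\kappa s(\Omega_\delta)}$ and $\Gamma''=-\kappa\mu$. Dividing \eqref{Eq: bubble} by $\mu\int_{\partial\Omega_\delta}f$, we obtain
$$\kappa\int_{\partial\Omega_\delta}f\leq\frac\mu8\sup f+C_2.$$
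Since $\mu\to0$ as $\delta\to0$, this contradicts \eqref{Eq: weighted area} and the choice of $\kappa$.
\end{proof}

We need one more inequality, which is familiar for cuts in graphs. Given three sets $U_1,U_2,U_3$ of finite perimeter, let $U_i'$ be the set of points that lie in $U_i$ and in neither of the other two. Then
\begin{equation}\label{Eq: three sets}
P(U_1\cap U_2\cap U_3)+\sum_{i=1}^3P(U_i')\leq\sum_{i=1}^3P(U_i).
\end{equation}
Indeed, the four sets on the left partition the points that lie in an odd number of the $U_i$. If the boundaries are smooth and transverse, almost every point of $\partial U_i$ therefore lies on the boundary of exactly one of the four sets. The general case follows by approximation and lower semicontinuity.

\begin{proof}[Proof of Theorem \ref{Thm: ends}]
Let $W_1,\dots,W_m$, with $m\geq2$, be distinct unbounded components of the complement of a compact smooth domain. We bound $m$ independently of the domain. By Proposition \ref{Prop: touch} there are $W_i$-minimizers $\Omega_i$ whose boundaries meet $K$. Put $K'=\{d_K\leq1\}$. The density estimate gives
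$$\vol(\Omega_i\cap K')\geq c_K,$$
where $c_K>0$ depends only on the geometry of $K'$.

Consider any three indices, say $1,2,3$. Choose $U_{i,j}\in\cC(W_i)$ with $U_{i,j}\to\Omega_i$ and $P(U_{i,j})\to a(W_i)$. Since the $W_i$ are disjoint, $U_{i,j}'$ also belongs to $\cC(W_i)$, and so $P(U'_{i,j})\geq a(W_i)$. Letting $j\to\infty$ in \eqref{Eq: three sets} gives $P(\Omega_1\cap\Omega_2\cap\Omega_3)=0$. As $\Omega_1\neq M$, the intersection is empty.

Thus almost every point lies in at most two of the $\Omega_i$, and $m\leq2\vol(K')/c_K$.
\end{proof}

\section{Splitting and an application}

In this section $H\geq0$ on all of $M$. We may therefore take $K$ to be any small closed geodesic ball.

\subsection{Manifolds with two ends}

\begin{proof}[Proof of Theorem \ref{Thm: splitting}]
Since $M$ has more than one end, there is a set $W$ as in Section 4. A {\it leaf} will mean a connected component of the boundary of a $W$-minimizer. Apply Proposition \ref{Prop: touch} to balls shrinking to a given point. Compactness and the density estimates show that every point of $M$ lies on a leaf.

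\medskip
{\bf Step 1.} {\it Leaves are smooth and totally geodesic, and $\Ric(\nu,\nu)=0$ along them.}

The boundary of a $W$-minimizer is minimal and stable and has finite area. By \eqref{Eq: Q} and \eqref{Eq: cutoffs}, the quantities $H(\nu)$, $\beta$, $b$ and $A_+$ of Section 2 vanish on its regular part. Then \eqref{Eq: Yano} gives $\Ric(\nu,\nu)+|A|^2=0$.

The vector $\nu$ minimizes $H$, so a classical observation of Berger applies. For a unit vector $z\in\cH$, the average of $H(\nu+se^{i\theta}z)$ over $\theta$ equals
$$4s^2\big(\sec(\nu,z)+\sec(\nu,Jz)\big)+O(s^4).$$
The coefficient of $s^2$ is therefore nonnegative. Summing over a unitary basis of $\cH$ gives $\Ric(\nu,\nu)\geq0$. Hence $A=0$ and $\Ric(\nu,\nu)=0$. Every tangent cone is now an area-minimizing boundary with flat regular part, and so is a hyperplane. Thus there are no singular points.

\medskip
{\bf Step 2.} {\it Leaves are compact, and two leaves that meet coincide.}

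Let $\Sigma$ be a leaf. The field $\xi=J\nu$ and the restriction of $J$ to $\cH$ are parallel on $\Sigma$. So the Riemannian product $\Sigma\times S^1$ is K\"ahler, for the complex structure that equals $J$ on $\cH$ and sends $\partial_\theta$ to $\xi$. Its curvature tensor agrees with that of $M$ on $\cH$, and vanishes when any entry is $\xi$ or $\partial_\theta$. Hence it is a complete K\"ahler manifold with $H\geq0$ and finite volume. By Proposition \ref{Prop: infinite volume} it is compact.

The inequality $P(U\cup U')+P(U\cap U')\leq P(U)+P(U')$, applied to minimizing sequences, shows that the union of two $W$-minimizers is a $W$-minimizer. Its boundary is smooth by Step 1, so two leaves cannot cross transversally. Two leaves that are tangent at a point coincide, because they are complete and totally geodesic.

\medskip
{\bf Step 3.} {\it Every leaf has a product neighborhood whose slices are leaves.}

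We use the foliation argument of \cite{BBN10}. The Jacobi operator of a leaf $\Sigma_0$ is its Laplacian. By the implicit function theorem, a neighborhood of $\Sigma_0$ is foliated by graphs $\Sigma_s$ of constant mean curvature $h(s)$, with $h(0)=0$. Their normal speed $\phi>0$ satisfies
$$h'=-\Delta\phi-(\Ric(\nu,\nu)+|A|^2)\phi.$$
Divide by $\phi$, integrate, and use \eqref{Eq: Yano}:
\begin{equation}\label{Eq: ODE}
h'\int_{\Sigma_s}\frac1\phi\leq-\int_{\Sigma_s}|\nabla\log\phi|^2+\frac{h^2}8\,|\Sigma_s|.
\end{equation}
Thus $h'\leq Ch^2$. It follows that $h\leq0$ for $s\geq0$ and $h\geq0$ for $s\leq0$. By the first variation, the areas satisfy $|\Sigma_s|\leq|\Sigma_0|$.

Now replace $\Sigma_0$ by $\Sigma_s$ in the boundary of the minimizer. By \eqref{Eq: local} we must have $|\Sigma_s|=|\Sigma_0|$, and the new set is again a $W$-minimizer. So $\Sigma_s$ is a leaf and is totally geodesic. Then $h\equiv0$, and \eqref{Eq: ODE} shows that $\phi$ is constant on each $\Sigma_s$. Hence the metric is a product near $\Sigma_0$.

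\medskip
By Steps 2 and 3, the leaves are the compact fibers of a Riemannian submersion onto a complete connected one-dimensional manifold, and this submersion is locally a Riemannian product. Since $M$ is non-compact, the base is $\R$, and $M=\R\times\Sigma$. The fields $\nu$ and $J\nu$ are parallel. By the de Rham theorem they span a flat K\"ahler factor $\C$ of the universal cover.
\end{proof}

\subsection{Homology in codimension one}

\begin{proof}[Proof of Corollary \ref{Cor: homology}]
If $H_{2n-1}(M;\mathbb Z)\neq0$, there is a closed connected oriented hypersurface $Y$ that is not null-homologous. If $Y$ separates $M$, both sides are unbounded, and Theorem \ref{Thm: splitting} applies.

Otherwise, intersection with $Y$ defines a connected infinite cyclic cover $\widehat M$. A lift of $Y$ is compact and divides $\widehat M$ into two unbounded parts. By Theorem \ref{Thm: splitting}, $\widehat M=\R\times\Sigma$ with $\Sigma$ closed. An infinite discrete group of isometries of such a product acts cocompactly. So $M$ is compact, contrary to our assumption.
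\end{proof}

\end{document}
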